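\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[a4paper,textwidth=155mm,textheight=235mm,centering]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ee}{\mathrm e}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sh}{\mathsf s}
\newcommand{\ASL}{\mathrm{ASL}_2(\RR)}
\allowdisplaybreaks[2]
\title[The divisor and circle problems]{The Exponent $31/100$\\ in the Divisor and Circle Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the error terms in Dirichlet's divisor problem and in
Gauss's circle problem are $O_\epsilon(x^{31/100+\epsilon})$. This
improves the exponents $131/416$ of Huxley and $0.314483\ldots$ of Li
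and Yang, and passes the limit $5/16$ associated with the
Bombieri--Iwaniec--Mozzochi method. For large frequencies, we view
the arcs of a hyperbola as unipotent orbits in the space of affine
lattices and apply a weighted decoupling inequality there. For the
remaining frequencies, the same inequality is applied to polynomials
of degrees five and four, together with a four-variable spacing
estimate.
\end{abstract}
\maketitle

\section{Introduction}

Let $d(n)$ be the number of divisors of $n$, and let $r(n)$ be the
number of representations of $n$ as a sum of two squares. With
$\gamma_0$ denoting Euler's constant, put
\[
 \Delta_d(x)=\sum_{1\le n\le x}d(n)-x\log x-(2\gamma_0-1)x,\qquad
 \Delta_r(x)=\sum_{1\le n\le x}r(n)-\pi x .
\]
The divisor and circle problems ask for the order of these two
functions. Both are conjectured to be $O_\epsilon(x^{1/4+\epsilon})$.
Voronoi and Sierpi\'nski obtained the exponent $1/3$; see \cite{IKKN}
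for the later history. Iwaniec and Mozzochi~\cite{IM} reached $7/22$ by
adapting the method of Bombieri and Iwaniec~\cite{BI}, and
Huxley~\cite{Huxley} reached $131/416=0.314903\ldots$. The best
exponent known to us is $0.314483\ldots$, due to Li and Yang~\cite{LY}.
They follow Bourgain and Watt in applying decoupling to the first
spacing problem of that method. The value $5/16=0.3125$ is generally
regarded as the limit of the method.

Our main theorem gives an exponent below this limit. It does not reach
the conjectured exponent $1/4$, which remains open.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ and all $x\ge2$,
\[
 |\Delta_d(x)|+|\Delta_r(x)|\ll_\epsilon x^{31/100+\epsilon}.
\]
\end{theorem}

A Fourier expansion reduces both problems to averages over $h\asymp H$
of the sums $\sum_{m\asymp M}\ee(hx/m)$. Let $T=Hx/M$ be the size of
the phase. In the main range of $M$, and for $T\ge x^{16/25}$, we prove
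the bound $x^{5/12}T^{-1/6}$, up to a small power of $x$; see
Proposition~\ref{prop:large}. After an affine change of variables, a
short arc of the hyperbola becomes an arc of a fixed parabola. Its
contribution is then an ergodic sum for a unipotent map on the space of
affine lattices. Three directions in that space change the phase by
multiples of $u$, $u^2$ and $u^3$. Decoupling for the twisted cubic
therefore gives a weighted twelfth moment estimate. We transfer it to
the hyperbola by showing that different arcs give different lattices.

For $T<x^{16/25}$ this bound is too weak. There we apply the van der
Corput $B$-process and study $\sum_{a,b}\ee(2\sqrt{xab})$ through the
Taylor polynomials of degree five in $a$. A spacing estimate shows that
few pairs $(a,b)$ give nearly the same polynomial, so that both
variables contribute to the saving. The weights in the moment estimate
yield a further saving because the leading coefficient is small. To
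control the weights, we repeat the argument in degree four for the
differenced phase. The result is Proposition~\ref{prop:small}.

Several earlier ideas enter the proof. The analytic input is the
decoupling theorem of Bourgain, Demeter and Guth~\cite{BDG}. Our
weighted inequality is a form of the refined decoupling of Guth,
Iosevich, Ou and Wang~\cite{GIOW}, also observed by Du and Zhang. We
prove it by iterating local approximations, as Beltran, Hickman and
Sogge~\cite{BHS} do for variable coefficients. The link between lattice
points near a parabola and unipotent orbits of affine lattices is due
to Elkies and McMullen~\cite{EM}. The combination of a Vinogradov mean
value with the spacing of the two highest Taylor coefficients follows
Heath-Brown~\cite{HB}.

Section~\ref{sec:reduction} deduces Theorem~\ref{thm:main} from the two
propositions, which are proved in Sections~\ref{sec:large}
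and~\ref{sec:small}. The weighted inequality is stated and proved in
Appendix~\ref{app:dec}.

Write $\ee(t)=\exp(2\pi it)$, let $\|t\|$ be the distance from $t$ to
$\ZZ$, and put $\psi(t)=t-\lfloor t\rfloor-\frac12$. We fix a
sufficiently small $\varepsilon>0$, take $x$ large, and set
\[
 K=\lceil x^\varepsilon\rceil,\qquad Q=K^6 .
\]
The relation $U\lesssim V$ means $|U|\ll K^{C}V$ with an
\emph{absolute} exponent $C$, and $U\approx V$ means
$U\lesssim V\lesssim U$. Implied constants may depend on $\varepsilon$.
A quantity is \emph{negligible} if it is $O_N(x^{-N})$ for every $N$.
A range $a\asymp A$ means $c_1A\le a\le c_2A$ for fixed $c_1,c_2>0$.
We fix a smooth $\chi:\RR\to[0,1]$, equal to one on $[-1,1]$ and
supported in $[-2,2]$.

\section{Reduction of the error terms}\label{sec:reduction}

\subsection{Smoothing and Fourier expansion}

Let $\chi_4$ be the nontrivial character modulo $4$. The hyperbola
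method, with $r=4(1*\chi_4)$ in the second case, gives the classical
formulas
\begin{align*}
 \Delta_d(x)&=-2\sum_{m\le\sqrt x}\psi(x/m)+O(1),\\
 \tfrac14\Delta_r(x)&=-\sum_{m\le\sqrt x}\chi_4(m)\psi(x/m)
 +\sum_{m\le\sqrt x}\Bigl[\psi\Bigl(\frac x{4m}-\frac34\Bigr)
 -\psi\Bigl(\frac x{4m}-\frac14\Bigr)\Bigr]+O(1).
\end{align*}
For real $\sigma,\rho$ and an interval $I\subset[1,C_0\sqrt x]$, put
\[
 \mathcal R=\sum_{m\in I\cap(\ZZ+\sigma)}\psi(x/m-\rho).
\]
Let $\vartheta\le1/2$ be the infimum of the exponents $\theta$ such
that, for every fixed $C_0$, one has $\mathcal R\ll x^\theta$ uniformly
in $I,\sigma,\rho$. The sums in both formulas are combinations of sums
$\mathcal R$, with $x/4$ in place of $x$ in the second formula. It thus
suffices to prove $\vartheta\le31/100$. We assume from now on that
\begin{equation}\label{eq:assume}
 \vartheta>31/100,\qquad 3\varepsilon<\vartheta-31/100 .
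\end{equation}

Put $\Gamma=(\ZZ+\sigma)\times(\ZZ+\rho)$. Comparing $\mathcal R$ at
$\rho+\delta$ and at $\rho-\delta$ gives, for $2\le M\ll\sqrt x$ and
$\delta>0$,
\begin{equation}\label{eq:near}
 \#\{(m,n)\in\Gamma:M/2\le m\le3M,\ |n-x/m|<\delta\}
 \ll\delta M+x^{\vartheta+\varepsilon}.
\end{equation}

The terms of $\mathcal R$ with $m\le x^{\vartheta-\varepsilon}$ are
estimated trivially. Divide the others into dyadic ranges $m\asymp M$,
and put $\delta=x^{\vartheta-\varepsilon}/M$. Fix a smooth probability
density supported in $[-1,1]$, rescale it to $[-\delta,\delta]$, and
let $\psi_\delta$ be its convolution with $\psi$. Since $\psi(t)-t$ is
nonincreasing,
\[
 \psi_\delta(t+\delta)-2\delta\le\psi(t)\le\psi_\delta(t-\delta)+2\delta .
\]
As $\rho$ is arbitrary, we may replace $\psi$ by $\psi_\delta$ at a
total cost $O(x^{\vartheta-\varepsilon}\log x)$. In the Fourier series
of $\psi_\delta$, the frequencies $|h|>K/\delta$ are negligible.

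Apply a smooth partition of unity in $\log|h|$ at scale $Q^{-2}$, and
cut the range of $m$ into intervals of relative length at most
$Q^{-2}$. We obtain $\lesssim1$ blocks
\begin{equation}\label{eq:block}
 \mathcal S=\frac1H\sum_{h\in\ZZ}W\bigl(Q^2(h/H-1)\bigr)
 \sum_{m\in I\cap(\ZZ+\sigma)}\ee\bigl(h(\rho-x/m)\bigr)
\end{equation}
and their complex conjugates. Here $W$ is supported in $[-1,1]$, each
of its derivatives is uniformly bounded, and
\begin{equation}\label{eq:range}
 \begin{gathered}
 I\subset[M,(1+Q^{-2})M],\qquad x^{3/10}\le M\ll\sqrt x,\qquad H\ge1,\\
 T:=Hx/M\le x^{1-\vartheta+3\varepsilon}\le x^{69/100}.
 \end{gathered}
\end{equation}

\subsection{The required block estimates}

Both of the following bounds are uniform over the blocks
\eqref{eq:block} satisfying \eqref{eq:range}.

\begin{proposition}\label{prop:large}
If $M\ge x^{79/200}$ and $T\ge x^{16/25}$, then
$\mathcal S\lesssim x^{5/12}T^{-1/6}$.
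\end{proposition}

\begin{proposition}\label{prop:small}
If $T\le x^{16/25}$, then $\mathcal S\lesssim x^{31/100}$.
\end{proposition}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $M<x^{79/200}$, the exponent pair $(2/7,4/7)$ (see
\cite[Chapter~3]{GK}) gives
\[
 \mathcal S\ll(T/M)^{2/7}M^{4/7}
 \le x^{\frac27(\frac{69}{100}+\frac{79}{200})}=x^{31/100}.
\]
The two propositions cover all other blocks, and
$\frac5{12}-\frac16\cdot\frac{16}{25}=\frac{31}{100}$. Hence
\[
 \mathcal R\ll x^{\vartheta-\varepsilon}\log x+x^{31/100+C\varepsilon}
\]
with $C$ absolute. For small $\varepsilon$, this contradicts
\eqref{eq:assume} and the definition of $\vartheta$.
\end{proof}

\section{From arcs of the hyperbola to affine lattices}\label{sec:large}

This section proves Proposition~\ref{prop:large}. Put $\Omega=Q^4$ and
$\kappa=(\Omega/T)^{1/2}$. Let $D$ be the largest power of $K$ with
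$\Omega\kappa D^3\le1$, and set $\beta=\kappa D$ and
$V=1/(x\kappa^3)$. Then
\begin{equation}\label{eq:sizes}
 \begin{gathered}
 D\approx T^{1/6},\qquad T^{-1/3}\lesssim\beta\le T^{-1/3},\qquad
 V\approx T^{3/2}/x,\\
 \beta D^2\le\Omega^{-1},\qquad H\ge x^{7/200},\qquad
 \kappa M\ge x^{1/20}.
 \end{gathered}
\end{equation}

\subsection{Localization}

For $z>0$, define an affine map $\mathsf g_z:(m,n)\mapsto(u,v)$ by
\[
 m=z(1+\kappa u),\qquad n=\frac xz(1-\kappa u+\kappa^2v).
\]
Its determinant is $V$, and
\begin{equation}\label{eq:phase}
 H(n-x/m)=\frac Mz\,\Omega\Bigl(v-u^2+\frac{\kappa u^3}{1+\kappa u}\Bigr).
\end{equation}
Let $X$ be the space of affine lattices of covolume $V$ in the
$(u,v)$-plane. Let $\mu$ be its probability measure invariant under
$\ASL=\mathrm{SL}_2(\RR)\ltimes\RR^2$. Put
$\Lambda_z=\mathsf g_z\Gamma\in X$. The map
$\sh(u,v)=(u-1,v-2u+1)$ belongs to $\ASL$ and preserves $v-u^2$. Its
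powers are
\[
 \sh^j(u,v)=(u-j,\ v-2ju+j^2).
\]

We call $(u/D,v/D^2)$ the \emph{arc coordinates}. Let $\mathcal W$ be
the set of elements of $\ASL$ whose coefficients, in arc coordinates,
are within $\beta/K$ of those of the identity. Choose
$\mathsf v\in\mathcal W$ according to normalized Haar measure, and
independently choose $z\in[M,(1+Q^{-2})M]$ according to normalized
$dz/z$. Let $\nu$ be the law of $\mathsf v\Lambda_z$.

Fix $\phi\in C_c^\infty((-1,1))$ with $\sum_{j\in\ZZ}\phi(u-j)=1$.
Write $t=\Omega(v-u^2)$. For $|\omega_1|\le Q$ and $|\omega_2|\le1/Q$,
define
\begin{gather*}
 f(u,v)=\phi(u)\,\ee(\omega_1u/D)\,\chi\Bigl(\frac t{2Q^3}\Bigr)
 \ee\bigl((1+\omega_2)t\bigr),\\
 F(\Lambda)=\sum_{(u,v)\in\Lambda}f(u,v),\qquad
 S_\omega=\sum_{0\le j<D}\ee(\omega_1j/D)\,F\circ\sh^j .
\end{gather*}
The function $f$ is supported in the disc of radius $2$. Its
derivatives of order $i$ are $O_i(\Omega^i)$, and integration by parts
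in $v$ shows that $\int f$ is negligible.

\begin{lemma}\label{lem:local}
We have
$\displaystyle\mathcal S\lesssim\beta^{-1}\sup_\omega\int|S_\omega|\,d\nu+\beta M$.
\end{lemma}

\begin{proof}
Poisson summation in $h$ gives, with negligible error,
\[
 \mathcal S=Q^{-2}\sum_{(m,n)\in\Gamma,\ m\in I}\Psi\bigl(H(n-x/m)\bigr),
 \qquad \Psi(t)=\ee(t)\,\widehat W(-t/Q^2)\,\chi(t/Q^3).
\]
Fix a nonzero smooth $\chi_0\ge0$ supported in $[1/4,3/4]$, and put
\[
 E(z)=\sum_{(m,n)\in\Gamma}\chi_0\Bigl(\frac{m/z-1}\beta\Bigr)
 \Psi\bigl(H(n-x/m)\bigr).
\]
The integral $\int_0^\infty\chi_0((m/z-1)/\beta)\,dz/z$ is independent
of $m$ and is $\asymp\beta$. Estimating trivially the terms within
$O(\beta M)$ of an endpoint of $I$, we get
\[
 \mathcal S\lesssim\beta^{-1}\int_I|E(z)|\,\frac{dz}z+\beta M .
\]

Fix $\mathsf v\in\mathcal W$. Write $E(z)$ as a sum over the points
$(u,v)\in\mathsf v\Lambda_z$, and use the variables $\xi=u/D$ and $t$.
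By \eqref{eq:phase} and $\Omega\kappa D^3=\Omega\beta D^2\le1$, on the
support of the summand we have
\[
 H(n-x/m)=\frac Mz\,t+\varrho_1\Bigl(\xi,\frac t{\Omega D^2}\Bigr),
 \qquad
 \frac{m/z-1}\beta=\xi+\beta\varrho_2\Bigl(\xi,\frac t{\Omega D^2}\Bigr),
\]
where $\varrho_1,\varrho_2$ and their derivatives of each order are
uniformly bounded. Also $M/z=1+O(Q^{-2})$. The summand is therefore
$\ee(t)a(\xi,t)$, where $a$ is supported in
$[1/5,4/5]\times[-2Q^3,2Q^3]$ and
$\partial_\xi^i\partial_t^ja\ll_{i,j}Q^{-2j}$.

On this support, $\chi(t/(2Q^3))\sum_{0\le j<D}\phi(u-j)=1$. Insert
this factor and apply Fourier inversion to $a$. Since
$\widehat a(\omega)\ll_NQ^3(1+|\omega_1|+Q^2|\omega_2|)^{-N}$, we
obtain
\[
 E(z)\ll Q^3\int_{|\omega_1|\le Q,\ |\omega_2|\le1/Q}
 |S_\omega(\mathsf v\Lambda_z)|\,d\omega
\]
with negligible error. Now average over $\mathsf v$ and $z$.
\end{proof}

\subsection{The three directions}\label{sec:directions}

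We check the hypotheses of Proposition~\ref{prop:dec} with $k=3$. Put
\[
 G(\Lambda)=|F(\Lambda)|+x^{-10}\,\#\{(u,v)\in\Lambda:u^2+v^2\le9\}.
\]
Consider the linear divergence-free vector fields
\[
 Y_1=u\,\partial_v,\qquad
 Y_2=\tfrac13(v\,\partial_v-u\,\partial_u),\qquad
 Y_3=-\tfrac12v\,\partial_u .
\]
For $q=v-u^2$, they satisfy
\begin{equation}\label{eq:fields}
 Y_1q=u,\qquad Y_2q=u^2+q/3,\qquad Y_3q=u^3+uq .
\end{equation}
Let $\mathsf u_{L,c}\in\ASL$ be the time-one map of
$\Omega^{-1}\sum_{l=1}^3c_lL^{-l}Y_l$.

In the coordinates $(u',v')=\sh^j(u,v)$ one has $u=u'+j$,
$v=v'+2ju'+j^2$, $\partial_u=\partial_{u'}-2j\partial_{v'}$ and
$\partial_v=\partial_{v'}$. The coefficients of $Y_l$ thus become
polynomials in $j$ of degree at most $l$. For $0\le j<L$, it follows
that
\[
 \sh^j\mathsf u_{L,c}\sh^{-j}=\exp\bigl(\Omega^{-1}Z_{L,j}(c)\bigr),
\]
where $Z_{L,j}$ is a linear map of bounded norm into the Lie algebra
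of $\ASL$. This gives hypothesis~(i), with
$\mathcal V=\{\exp Z:|Z|\le CQ/\Omega\}$.

The function $c\mapsto F(\sh^j\mathsf u_{L,c}\Lambda)$ is a sum of
one term for each $(u',v')\in\sh^j\Lambda$. A term that is nonzero for
some $|c|\le2Q$ has $|u'|\le2$, $u'^2+v'^2\le9$ and $q\ll1/Q$. Let
$\Phi(c)$ be the value of $\Omega q$ at the moved point. By
\eqref{eq:fields},
\[
 \nabla\Phi(c)=\gamma\Bigl(\frac{u'+j}L\Bigr)+O(1/Q),\qquad
 \partial^\alpha\Phi(c)\ll_\alpha\Omega^{1-|\alpha|}\quad(|\alpha|\ge2),
\]
where $\gamma(s)=(s,s^2,s^3)$. The first coordinate of the moved point
has derivatives $O_\alpha(\Omega^{-|\alpha|})$. By the chain rule, the
term equals $\ee(c\cdot\gamma((u'+j)/L))$ times a function with
derivatives $O_\alpha(Q^{-|\alpha|})$. This is hypothesis~(ii).

\subsection{Two mean squares}

For a fixed compact set $\mathcal B\subset\ASL$, put
$G_{\mathcal B}=\sup_{\mathsf w\in\mathcal B}G\circ\mathsf w$. From now
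on $G^*=G_{\mathcal B}$, where $\mathcal B$ is a fixed compact
neighborhood of the identity. It contains any bounded power of
$\mathcal V$ when $x$ is large. Put
$\mathcal M=\sum_{0\le j<D}(G^*\circ\sh^j)^2$.

We need an elementary estimate. For $0<U\le x$ and $0<\delta<1/2$, let
\[
 N_{U,\delta}(z)=\#\{1\le a\le U:\|ax/z^2\|\le\delta\}.
\]
Then
\begin{equation}\label{eq:overlap}
 \int_M^{2M}N_{U,\delta}(z)^2\,\frac{dz}z\lesssim U\delta+(U\delta)^2 .
\end{equation}
Indeed, $\theta=x/z^2$ runs over an interval of length
$\asymp x/M^2\gg1$, so we may integrate over $\theta\in\RR/\ZZ$
instead. Let $a'\le a$. The conditions
$\|a\theta\|,\|a'\theta\|\le\delta$ define $O((a,a')+\delta a)$
intervals, each of length at most $2\delta/a$. Summing over $a,a'$
gives \eqref{eq:overlap}.

\begin{lemma}\label{lem:squares}
We have $\int(G^*)^2\,d\mu\lesssim1/V$ and
$\int\mathcal M\,d\nu\lesssim D/V$.
\end{lemma}

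\begin{proof}
Average over translations and apply Siegel's mean value
theorem~\cite{Siegel}. For bounded $g$ of compact support, this gives
\[
 \int_X\Bigl|\sum_{\Lambda}g\Bigr|^2d\mu
 =V^{-1}\int|g|^2+V^{-2}\Bigl|\int g\Bigr|^2 .
\]
By Sobolev's inequality on $\ASL$, the mean square of
$\sup_{\mathcal B}|F\circ\mathsf w|$ is bounded by such expressions.
Here $g$ runs over the Lie derivatives of $f$ of order at most three.
Each such $g$ is $\lesssim1$ and has zero or negligible integral. The
second term of $G$ contributes $O(x^{-20}(V^{-1}+V^{-2}))$. This proves
the first bound.

For the second, fix $0\le j<D$ and put $z_j=z(1+\kappa j)$. A direct
substitution shows that $\mathsf g_{z_j}\mathsf g_z^{-1}\sh^{-j}$ is
the map
\[
 (u,v)\longmapsto
 \Bigl(\frac u{1+\kappa j},\ (1+\kappa j)v+O(\kappa j^2)u+\kappa j^3\Bigr).
\]
It is within $O(1/\Omega)$ of the identity. For
$\mathsf v\in\mathcal W$, the map $\sh^j\mathsf v\sh^{-j}$ is within
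$O(\beta)$ of the identity in arc coordinates, and hence within
$O(\beta D^2)=O(1/\Omega)$ in the coordinates $(u,v)$. Thus
$\sh^j\mathsf v\Lambda_z\in\mathcal B\Lambda_{z_j}$. It suffices to
show, for every fixed compact $\mathcal B'$, that
\begin{equation}\label{eq:sample}
 \int_M^{2M}G_{\mathcal B'}(\Lambda_z)^2\,\frac{dz}z\lesssim\frac1V .
\end{equation}

Suppose first that $V\ge1$. We have $G_{\mathcal B'}(\Lambda_z)\ll N(z)$,
where $N(z)$ counts the points of $\Lambda_z$ in a fixed disc. The
corresponding $(m,n)\in\Gamma$ satisfy $|m/z-1|\ll\kappa$ and
$|n-x/m|\ll\Omega/H$. Since $M/H=x/T\ge x^{\vartheta-3\varepsilon}$,
the count \eqref{eq:near} yields
\[
 \int_M^{2M}N(z)\,\frac{dz}z\lesssim\frac{\kappa M}H\le\frac1V .
\]
The difference $(a,b)$ of two such points satisfies $|a|\ll\kappa M$
and $|b+ax/z^2|\ll\Omega/H$. By \eqref{eq:sizes}, $\Omega/H=o(1)$.
Hence $N\le1+2N_{U,\delta}$, where
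$U\delta\asymp\kappa M\Omega/H=1/V$. It follows that
$N^2\ll N+N_{U,\delta}^2$, and \eqref{eq:overlap} gives
\eqref{eq:sample}.

Suppose now that $V<1$. Apply Poisson summation to
$F(\mathsf w\Lambda_z)$ for $\mathsf w\in\mathcal B'$. The zero
frequency and the frequencies of length exceeding $K\Omega$ are
negligible. Each other frequency contributes $O(1/V)$. The frequencies
are
\[
 \bigl(\kappa z(b-ax/z^2),\ ax\kappa^2/z\bigr),\qquad(a,b)\in\ZZ^2 .
\]
The remaining ones therefore have $|a|\ll KH$ and
$|b-ax/z^2|\ll K\Omega/(\kappa M)=o(1)$. Consequently
\[
 G_{\mathcal B'}(\Lambda_z)\ll V^{-1}N_{U,\delta}(z)+x^{-5},\qquad
 U\delta\lesssim\frac H{\kappa M}\lesssim V .
\]
Again \eqref{eq:overlap} gives \eqref{eq:sample}.
\end{proof}

\subsection{Separation of the arcs}

\begin{lemma}\label{lem:density}
The density $\varpi=d\nu/d\mu$ satisfies
$\int\varpi\,d\nu\lesssim VD^3$.
\end{lemma}

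\begin{proof}
Use the product of a fixed Haar measure on $\mathrm{SL}_2(\RR)$ and
$du\,dv$. Then $\mathcal W$ has measure $\approx\beta^5D^3$, and the
stabilizer of a point of $X$ has covolume $\asymp V$. Unfolding gives
\begin{equation}\label{eq:unfold}
 \varpi(\Lambda)\lesssim\frac V{\beta^5D^3}\int_M^{2M}
 \#\{\mathsf v'\in\mathcal W:\mathsf v'\Lambda_{z'}=\Lambda\}\,\frac{dz'}{z'} .
\end{equation}
Let $\Lambda=\mathsf v\Lambda_z=\mathsf v'\Lambda_{z'}$, and put
$\mathsf w=\mathsf v'^{-1}\mathsf v$. In arc coordinates, its linear
part $(w_{ij})$ is within $O(\beta/K)$ of the identity. The map
$\mathsf g_{z'}^{-1}\mathsf w\mathsf g_z$ preserves $\Gamma$. Its linear
part
\[
 (n_{ij})=
 \begin{pmatrix}z'&0\\0&x/z'\end{pmatrix}
 \begin{pmatrix}1&0\\-1&\beta\end{pmatrix}(w_{ij})
 \begin{pmatrix}1&0\\1/\beta&1/\beta\end{pmatrix}
 \begin{pmatrix}1/z&0\\0&z/x\end{pmatrix}
\]
therefore lies in $\mathrm{SL}_2(\ZZ)$.

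We have $n_{12}=zz'w_{12}/(x\beta)\ll1/K$, so $n_{12}=w_{12}=0$. The
diagonal entries $w_{11}z'/z$ and $w_{22}z/z'$ are then positive
integers with product one, so both equal one. Finally,
\[
 n_{21}=\frac x{zz'}\bigl(w_{22}-w_{11}+\beta w_{21}\bigr)
 \ll\frac{x\beta}{KM^2}\le\frac{x^{21/100-16/75}}K=o(1).
\]
Thus $(n_{ij})$ is the identity, and
$z'/z-z/z'=-\beta w_{21}\ll\beta^2$.

For a given $z'$, two admissible maps $\mathsf w$ now have the same
linear part. They differ by a period of $\Lambda_z$ of length
$O(\beta/K)$ in arc coordinates. The corresponding $(a,b)\in\ZZ^2$
satisfies
\[
 |a|\le\beta^2M,\qquad|b+ax/z^2|\ll\frac{\beta^3x}{KM}\le\frac1{KH}.
\]
Hence \eqref{eq:unfold} gives
\[
 \varpi(\mathsf v\Lambda_z)\lesssim\frac V{\beta^3D^3}
 \bigl(1+N_{\beta^2M,1/H}(z)\bigr).
\]
Here $\beta^2M/H\le xT^{-5/3}\le1$ and $\beta^{-3}\approx D^6$. The
lemma follows from \eqref{eq:overlap}.
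\end{proof}

\subsection{Completion of the first block estimate}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
By \S\ref{sec:directions}, we may apply \eqref{eq:sampling} with
$p=12$. Lemmas~\ref{lem:squares} and~\ref{lem:density} give
\[
 \int|S_\omega|\,d\nu\lesssim(D/V)^{1/2}(VD^3)^{1/12}=D^{3/4}V^{-5/12},
\]
uniformly in $\omega$. By Lemma~\ref{lem:local} and \eqref{eq:sizes},
\[
 \mathcal S\lesssim T^{1/3}T^{1/8}T^{-5/8}x^{5/12}+x^{1/2}T^{-1/3}
 \ll x^{5/12}T^{-1/6}.\qedhere
\]
\end{proof}

\section{The remaining frequencies}\label{sec:small}

\subsection{The transformed sums}

For a family of real functions $f_b(a)$, with $a\asymp A$ and integers
$b\asymp B$, put
\[
 \eta(f)=\sup_{\theta\in\RR}\frac1{AB}\sum_{b\asymp B}\max_J
 \Bigl|\sum_{a\in J\cap(\ZZ+\theta)}\ee(f_b(a))\Bigr|,
\]
where $J$ runs over the subintervals of the range $a\asymp A$. A bound
for $\eta$ is understood to hold for every fixed choice of the
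constants in these ranges. Write
$\delta_hf_b(a)=f_b(a+h/2)-f_b(a-h/2)$.

Apply the $B$-process \cite[Lemma~3.6]{GK} to the sum over $m$ in
\eqref{eq:block}. Its error is $O(MT^{-1/2}+\log x)=O(x^{1/4})$. Its
weights are monotone and of size $MT^{-1/2}$. Partial summation gives
\begin{equation}\label{eq:B}
 \mathcal S\ll T^{1/2}\eta(f)+x^{1/4},\qquad
 f_b(a)=2\sqrt{xab}-\sigma a,\qquad A=T/M,\quad B=H .
\end{equation}
Note that $AB=T^2/x$ and $A\gg B$.

We shall use Heath-Brown's derivative test \cite[Theorem~1]{HB}. If
$k\ge3$, $A\le x$ and $|g_b^{(k)}(a)|\asymp T_0/A^k$, it states that
\begin{equation}\label{eq:HB}
 \eta(g)\lesssim(T_0/A^k)^{\frac1{k(k-1)}}+A^{-\frac1{k(k-1)}}
 +T_0^{-\frac2{k^2(k-1)}} .
\end{equation}
Suppose that the hypothesis holds for both $k=3$ and $k=4$. Using the
former when $T_0\le A^2$ and the latter otherwise, we get
\begin{equation}\label{eq:twelfth}
 \eta(g)\lesssim A^{-1/12}\qquad(A\le T_0\le A^3).
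\end{equation}

In the next two subsections, $k\in\{4,5\}$ and
\begin{equation}\label{eq:param}
 \begin{gathered}
 x^{1/10}\le A\le x,\qquad1\le B\le x,\qquad A\le T_0\ll A^k,\\
 R=T_0^{1/(k+1)},\qquad P=A/R,\qquad\lambda=T_0/A^k=RP^{-k}.
 \end{gathered}
\end{equation}
In particular, $R$ and $P$ exceed a fixed power of $x$. Set
\begin{equation}\label{eq:Theta}
 \Theta_k=\frac1{RP^{k-1}}+\frac1{R^3}+\frac1{BR^2}
 +\frac{(P+R^{1/2}P^{2-k/2})(R+B)}{A^2B}.
\end{equation}

\subsection{A four-variable spacing estimate}

\begin{lemma}\label{lem:spacing}
Let $\Phi_b(a)=cb^{1/2}a^{-7/2}$, where $|\Phi_B'(A)|\asymp\lambda$.
Let $\mathcal C$ count the solutions of
\[
 |\Phi_b'(a)-\Phi_{b'}'(a')|\ll P^{-k},\qquad
 \|\Phi_b(a)-\Phi_{b'}(a')\|\ll P^{1-k}
\]
with integers $b,b'\asymp B$ and with $a,a'\asymp A$ in a given coset
of $\ZZ$. Then $\mathcal C\lesssim(AB)^2\Theta_k$.
\end{lemma}

\begin{proof}
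Put $z_b=(b/B)^{1/9}$ and $\Phi=\Phi_B$. Then
\[
 \Phi_b(z_bs)=z_b\Phi(s),\qquad\Phi_b'(z_bs)=\Phi'(s).
\]
The first condition thus says that $|a/z_b-a'/z_{b'}|\ll P$. Majorize
the second condition by a Fej\'er kernel. For a suitable fixed
$w\in C_c^\infty(\RR)$ with $w\ge0$, we obtain
\[
 \mathcal C\ll P^{-k}\sum_{|\ell|\le P^{k-1}}\int_{s\asymp A}
 \Bigl|\sum_{b\asymp B}\sum_aw\Bigl(\frac{a/z_b-s}P\Bigr)
 \ee(\ell\Phi_b(a))\Bigr|^2ds .
\]

Define $\mathcal D(t)=\sum_{b\asymp B}z_b\ee(z_bt)$. Poisson summation
in $a$ expresses the inner double sum as a sum over $r\in\ZZ$, with
coefficients of modulus one, of the integrals
\[
 \int w\Bigl(\frac{s'-s}P\Bigr)\mathcal D\bigl(\ell\Phi(s')-rs'\bigr)\,ds' .
\]
We have $\ell\Phi^{(i)}\ll_iP^{-i}$ for $i\ge2$. Integration by parts,
for each $b$, shows that the terms with $|\ell\Phi'(s)-r|>K/P$ are
negligible. At most one $r$ remains. Cauchy's inequality gives
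\begin{equation}\label{eq:C}
 \mathcal C\lesssim1+P^{2-k}\sum_{|\ell|\le P^{k-1}}\sum_r
 \int_{\substack{s\asymp A\\|\ell\Phi'(s)-r|\le2K/P}}
 \bigl|\mathcal D(\ell\Phi(s)-rs)\bigr|^2ds .
\end{equation}

The term $\ell=r=0$ contributes $O(P^{2-k}AB^2)$. If $r=0$ and
$\ell\ne0$, then $|\ell|\lesssim1/(\lambda P)$. The numbers $z_b$ are
$\gg1/B$ apart, so the mean value theorem for exponential sums bounds
the integral by $O(AB+B^2/(|\ell|\lambda))$. Altogether, $r=0$
contributes
\[
 \lesssim P^{2-k}AB^2+B^2P^2/R+BP^2 .
\]
These are $(AB)^2$ times the first three terms of \eqref{eq:Theta}.

For $r\ne0$, restrict $|\ell|$ and $|r|$ to dyadic ranges. If
$|\ell|\asymp L$, then $|r|\asymp L\lambda$. Let $s_*$ solve
$\ell\Phi'(s_*)=r$, and write $s=\xi s_*$. Then
$|\xi-1|\ll K/(L\lambda P)$, and
\[
 \ell\Phi(s)-rs=-rs_*\bigl(\xi+\tfrac27\xi^{-7/2}\bigr),\qquad
 |r|s_*=c'|\ell|^{2/9}|r|^{7/9}\asymp L\lambda A\ll R^2,
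\]
where $c'$ is independent of $\ell,r$. Denote the absolute value of
the first expression by $t_{\ell,r}(\xi)$. Since $A/\lambda=P^{k+1}$,
these ranges contribute
\begin{equation}\label{eq:off}
 \lesssim\frac{P^2}L\sup_\xi\sum_{\ell,r}|\mathcal D(t_{\ell,r}(\xi))|^2 .
\end{equation}

We use two known counts. Fouvry and Iwaniec \cite[Lemma~1]{FI} show
that, for fixed nonzero $\alpha_1,\alpha_2$, the inequality
$|(\ell/\ell')^{\alpha_1}-(r/r')^{\alpha_2}|<\delta$ has
\[
 \ll L_1L_2\log(2L_1L_2)+\delta L_1^2L_2^2
\]
solutions with $\ell,\ell'\in[L_1,2L_1)$ and $r,r'\in[L_2,2L_2)$.
Hence, for fixed $\xi$, the number of pairs with
$|t_{\ell,r}-t_{\ell',r'}|\le1$ is $\lesssim\lambda L^2(1+L/A)$.

Robert and Sargos \cite[Theorem~2]{RS} show that, for fixed
$\alpha\ne0,1$, the inequality
$|b_1^\alpha+b_2^\alpha-b_3^\alpha-b_4^\alpha|\le\delta B^\alpha$ has
$O_\epsilon(B^\epsilon(B^2+\delta B^4))$ solutions with
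$b_i\in(B,2B]$. Split $\mathcal D$ into dyadic ranges, and take
$\alpha=1/9$ and $\delta\asymp R^{-2}$. This gives
\[
 \sum_{0\le n\ll R^2}\ \sup_{[n,n+1]}|\mathcal D|^4
 \ll\int_{|t|\ll R^2}\bigl(|\mathcal D|^4+|\mathcal D'|^4\bigr)dt
 \lesssim R^2B^2+B^4 .
\]
By Cauchy's inequality and $L\le P^{k-1}$, the expression
\eqref{eq:off} is
\[
 \lesssim P^2\lambda^{1/2}(1+P^{k-1}/A)^{1/2}B(R+B)
 \ll(R^{1/2}P^{2-k/2}+P)B(R+B).
\]
This is $(AB)^2$ times the last term of \eqref{eq:Theta}.
\end{proof}

\subsection{From spacing to cancellation}

\begin{proposition}\label{prop:poly}
Assume \eqref{eq:param}. Suppose that, for $i=k-1,k,k+1$,
\begin{equation}\label{eq:monomial}
 g_b^{(i)}(a)=\bigl(1+O(R^{-2})\bigr)\frac{d^i}{da^i}
 \bigl(cb^{1/2}a^{k-9/2}\bigr),\qquad|c|B^{1/2}A^{k-9/2}\asymp T_0 .
\end{equation}
Let $U\ge1$ be an integer with $U^kT_0\ll A^k$, and suppose that
$\eta(\delta_hg)\lesssim1/U$ for all integers $1\le h<U$. Then
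\[
 \eta(g)\lesssim(\Theta_k/U^k)^{\frac1{k(k+1)}}+1/R .
\]
\end{proposition}

\begin{proof}
We shall repeatedly use the following fact. If $N\ge1$ and $\varrho$ is
real with $\varrho',\varrho''\ll N$ on $[0,1]$, then
\begin{equation}\label{eq:separate}
 \ee(\varrho(s))=\sum_{i\in\ZZ}c_i\,\ee(is/2),\qquad
 c_i\ll\frac{N^2}{1+i^2}\qquad(0\le s\le1).
\end{equation}
This is the Fourier series of the even extension of period two.

Put $p=k(k+1)$. Since $U\le P$, we may let $D$ be the largest power of
$K$ with $DU\le P$. Let $X$ be the space of real polynomials
$y(n)=\sum_{l\le k}y_ln^l$, modulo the polynomials of degree less than
$k$ with integer coefficients. Thus $X=(\RR/\ZZ)^k\times\RR$. Let $\mu$
be Lebesgue measure on $X$. With $\lambda_0=QU^{-k}$, define
\begin{gather*}
 (\sh y)(n)=y(n+U),\qquad
 (\mathsf u_{L,c}y)(n)=y(n)+\sum_{l=1}^kc_l\Bigl(\frac n{LU}\Bigr)^l,\\
 F(y)=\chi(y_k/\lambda_0)\sum_{0\le n<U}\ee(y(n)),\qquad
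 G(y)=|F(y)|+\mathbf 1_{|y_k|\le4\lambda_0}.
\end{gather*}

Let $\mathcal V$ consist of the translations by polynomials $q$ with
$|q_l|\le CQU^{-l}$ for all $l$. Hypothesis~(i) of
Proposition~\ref{prop:dec} follows from the binomial theorem. In
$F(\sh^j\mathsf u_{L,c}y)$, the $n$th term is a constant of modulus one
times
\[
 \chi\Bigl(\frac{y_k+c_k(LU)^{-k}}{\lambda_0}\Bigr)\,
 \ee\Bigl(c\cdot\gamma\Bigl(\frac{jU+n}{LU}\Bigr)\Bigr).
\]
It vanishes for all $|c|\le2Q$ unless $|y_k|\le4\lambda_0$. This
gives~(ii). We take $\zeta=1$, so that
$S(y)=\chi(y_k/\lambda_0)\sum_{0\le n<DU}\ee(y(n))$. By
\eqref{eq:separate}, we may take
\begin{equation}\label{eq:Gstar}
 G^*(y)\lesssim\mathbf 1_{|y_k|\ll\lambda_0}\Bigl(1+\sum_{i\in\ZZ}
 \frac1{1+i^2}\Bigl|\sum_{0\le n<U}\ee\Bigl(y(n)+\frac{in}{2U}\Bigr)\Bigr|\Bigr).
\end{equation}
Parseval's identity in $y_1$ gives $\int(G^*)^2\,d\mu\lesssim U^{1-k}$.

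Fix the coset in the definition of $\eta(g)$. Let $y_{a,b}$ be the
Taylor polynomial of degree $k$ of $n\mapsto g_b(a+n)$. Let
$\mathcal W\subset X$ be given by $|q_l|\le P^{-l}$ for $1\le l\le k$;
its measure is $\asymp P^{-p/2}$. For $q\in\mathcal W$, the function
\begin{equation}\label{eq:remainder}
 s\longmapsto g_b(a+sP)-y_{a,b}(sP)-q(sP)
\end{equation}
has bounded first and second derivatives on $[0,1]$, because
$T_0(P/A)^{k+1}=1$.

For $\omega\in\RR$, let $\nu_\omega$ be the law of
$y_{a,b}+q+\omega n$, where $a\asymp A$, $b\asymp B$ and
$q\in\mathcal W$ are uniform and independent. On its support,
$|y_k|\ll U^{-k}$, so $\chi(y_k/\lambda_0)=1$. Average the sum over $a$
in $\eta(g)$ over the shifts $0\le n<DU$, and apply
\eqref{eq:separate} to \eqref{eq:remainder}. We get
\begin{equation}\label{eq:eta}
 \eta(g)\lesssim P^{-1}\sup_\omega\int|S|\,d\nu_\omega+1/R .
\end{equation}

It remains to estimate the two integrals against $\nu_\omega$ in
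\eqref{eq:sampling}. By \eqref{eq:Gstar}, and another application of
\eqref{eq:separate} to \eqref{eq:remainder}, for $0\le j<D$ we have
\begin{align*}
 \int(G^*\circ\sh^j)^2\,d\nu_\omega
 &\lesssim1+\sup_{\omega'}\frac1{AB}\sum_{a,b}
 \Bigl|\sum_{0\le n<U}\ee\bigl(g_b(a+jU+n)+\omega'n\bigr)\Bigr|^2\\
 &\ll U+U\sum_{1\le h<U}\eta(\delta_hg)\lesssim U .
\end{align*}
Hence $\int\mathcal M\,d\nu_\omega\lesssim P$.

Next, suppose that $y_{a,b}+\mathcal W$ meets $y_{a',b'}+\mathcal W$.
Let $\Phi_b$ be the derivative of order $k-1$ of the monomial in
\eqref{eq:monomial}. Its size is $R^2P^{1-k}$, so the relative error
$O(R^{-2})$ is admissible. Thus $(a,b,a',b')$ is counted in
Lemma~\ref{lem:spacing}. The density $\varpi$ of $\nu_\omega$ therefore
satisfies
\[
 \int\varpi\,d\nu_\omega=\int\varpi^2\,d\mu
 \ll\frac{P^{p/2}\,\mathcal C}{(AB)^2}\lesssim P^{p/2}\Theta_k .
\]
Now \eqref{eq:sampling} gives
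\[
 \int|S|\,d\nu_\omega\lesssim(PU^{-k})^{1/p}P^{1/2-1/p}
 (P^{p/2}\Theta_k)^{1/p}=P(\Theta_k/U^k)^{1/p}.
\]
Inserting this in \eqref{eq:eta} completes the proof.
\end{proof}

\subsection{Completion of the second block estimate}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
If $T\le x^{31/50}$, use $\eta(f)\ll1$ in \eqref{eq:B}. Otherwise put
$Y=(AB)^{1/2}=Tx^{-1/2}$ and write $T=Y^\tau$. Then
\[
 Y\ge x^{3/25},\qquad B\ll Y\ll A\le Y^2,\qquad
 \frac{32}7\le\tau\le\frac{31}6 .
\]
Since $x=Y^{2\tau-2}$, it suffices by \eqref{eq:B} to prove
\begin{equation}\label{eq:goal}
 \eta(f)\lesssim Y^{-(31-6\tau)/50}.
\end{equation}
The right side is at least $Y^{-1/14}$. If $T\le A^3$, then
\eqref{eq:twelfth} proves \eqref{eq:goal}. If $T>A^5$, the right side
is $\gg Y^{-1/50}$. In that case \eqref{eq:HB} with $k=6$ gives
$\eta(f)\lesssim Y^{-1/36}$, which suffices.

Assume now that $A^3<T\le A^5$. We apply Proposition~\ref{prop:poly}
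with $g=f$, $k=5$ and $T_0=T$. Here $R=T^{1/6}\ge Y^{3/4}$ and
$A\le R^2$. Hence
\begin{align*}
 \Theta_5&=\frac{R^3}{A^4}+\frac1{R^3}+\frac A{Y^2R^2}
 +\frac1{Y^2}\Bigl(1+\frac BR+\frac{R^2}{A^{3/2}}+\frac{RB}{A^{3/2}}\Bigr)\\
 &\ll\frac{R^3}{Y^4}+\frac1{Y^2}
 \Bigl(1+\frac YR+\frac{R^2}{Y^{3/2}}+\frac R{Y^{1/2}}\Bigr)
 \ll\frac{R^3}{Y^4}=Y^{\tau/2-4}.
\end{align*}
Choose
\[
 U=\lceil Y^u\rceil,\qquad
 u=\max\Bigl\{0,\frac{146-31\tau}{50}\Bigr\}\le\frac3{35}.
\]
If $u>0$, then $5u+\tau=(146-21\tau)/10\le5$. Thus $U^5T\ll A^5$ in
every case. Moreover,
\[
 \frac{5u+4-\tau/2}{30}\ge\frac{31-6\tau}{50}.
\]
Proposition~\ref{prop:poly} therefore yields \eqref{eq:goal}, once we
show that
\begin{equation}\label{eq:differenced}
 \eta(\delta_hf)\lesssim Y^{-3/35}\qquad(1\le h<U).
\end{equation}

There is nothing to prove unless $u>0$. In that case
$\tau+u\le146/31<33/7$. The phase $\delta_hf$ has derivatives of size
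$T'/A^i$, where $T'=Th/A\le Y^{33/7}/A$. If $A\ge Y^{6/5}$, then
$A\le T'\le A^3$, and \eqref{eq:twelfth} gives
$\eta(\delta_hf)\lesssim Y^{-1/10}$.

Suppose finally that $A<Y^{6/5}$. Then $Y^{10/3}\le T'\ll Y^{26/7}$.
We apply Proposition~\ref{prop:poly} again, with
\[
 g=\delta_hf,\qquad k=4,\qquad T_0=T',\qquad U'=\lceil Y^{1/14}\rceil .
\]
Now $Y^{2/3}\le R\ll Y^{26/35}$ and $U'^4T'\ll Y^4\ll A^4$. The
derivatives of $g$ agree with those of $h(xb/a)^{1/2}$ up to a relative
error $O(h^2/A^2)=O(R^{-2})$, which is \eqref{eq:monomial}. For
$1\le h'<U'$, the phase $\delta_{h'}g$ has derivatives of size
$T''/A^i$, where
\[
 A\le Y^2\le T''=T'h'/A\ll Y^{39/14}.
\]
In particular $T''\le A^3$, and \eqref{eq:twelfth} gives
$\eta(\delta_{h'}g)\lesssim1/U'$. Also $B\ge Y^{4/5}$ and $R+B\ll Y$,
so
\[
 \Theta_4\ll\frac{R^2}{A^3}+\frac1{R^3}+\frac1{BR^2}
 +\frac1Y\Bigl(\frac1R+\frac{R^{1/2}}A\Bigr)\ll Y^{-3/2}.
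\]
It follows that
\[
 \eta(\delta_hf)\lesssim\bigl(Y^{-3/2-2/7}\bigr)^{1/20}
 =Y^{-5/56}\le Y^{-3/35}.
\]
This proves \eqref{eq:differenced}, and hence the proposition.
\end{proof}

\appendix

\section{A weighted decoupling inequality}\label{app:dec}

Let $k\in\{3,4,5\}$, $p=k(k+1)$ and $\gamma(s)=(s,s^2,\ldots,s^k)$. We
use the theorem of Bourgain, Demeter and Guth~\cite{BDG} in the
following form; see also \cite[Theorem~1.2]{GLYZ}. For $0\le l<K$, let
$f_l$ be a Schwartz function on $\RR^k$ whose Fourier transform is
supported within $K^{-k}$ of $\gamma([(l-2)/K,(l+3)/K])$. Then, for
every $\epsilon>0$,
\begin{equation}\label{eq:BDG}
 \Bigl\|\sum_lf_l\Bigr\|_{L^p(\RR^k)}
 \ll_\epsilon K^\epsilon\Bigl(\sum_l\|f_l\|_{L^p(\RR^k)}^2\Bigr)^{1/2}.
\end{equation}
The overlap of the arcs is removed by splitting $l$ into a bounded
number of residue classes.

An \emph{automorphism} below is an invertible measure-preserving map.
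We write $\mathcal V^n$ for the set of products of $n$ elements of
$\mathcal V$. Suprema over these sets are assumed measurable; in our
two applications they are upper semicontinuous. We interpret $0/0$ as
zero.

\begin{proposition}\label{prop:dec}
Let $\sh$ be an automorphism of a $\sigma$-finite measure space
$(X,\mu)$, and let $\mathcal V=\mathcal V^{-1}$ be a set of
automorphisms containing the identity. Let $F,G$ be functions on $X$
with $|F|\le G$, and let $D=K^d\le x$.

Suppose that for each $L\in\{K,K^2,\ldots,K^d\}$ there is a measurable
family of automorphisms $\mathsf u_{L,c}$, with $c\in\RR^k$ and
$|c|\le2Q$, such that the following hold for $0\le j<L$.
\begin{enumerate}
\item[(i)] We have $\sh^j\mathsf u_{L,c}\sh^{-j}\in\mathcal V$.
\item[(ii)] For each $y\in X$, the function
$c\mapsto F(\sh^j\mathsf u_{L,c}y)$ is a sum of at most
$x^{10}G(\sh^jy)$ functions $a(c)\ee(c\cdot\gamma(s))$, each with
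$|s-j/L|\le2/L$ and $\partial^\alpha a\ll_\alpha Q^{-|\alpha|}$ for all
$\alpha$.
\end{enumerate}
Let $G^*\ge\sup_{\mathsf v\in\mathcal V^{2d}}G\circ\mathsf v$ and
$|\zeta|=1$. Put
\[
 S=\sum_{0\le j<D}\zeta^jF\circ\sh^j,\qquad
 \mathcal M=\sum_{0\le j<D}(G^*\circ\sh^j)^2 .
\]
Then
\begin{equation}\label{eq:weighted}
 \int\frac{|S|^p}{\mathcal M^{p/2-1}}\,d\mu\ll KD\int(G^*)^2\,d\mu .
\end{equation}
For every probability measure $\nu$ with density $\varpi=d\nu/d\mu$,
we consequently have
\begin{equation}\label{eq:sampling}
 \int|S|\,d\nu\lesssim\Bigl(D\int(G^*)^2\,d\mu\Bigr)^{\frac1p}
 \Bigl(\int\mathcal M\,d\nu\Bigr)^{\frac12-\frac1p}
 \Bigl(\int\varpi\,d\nu\Bigr)^{\frac1p}.
\end{equation}
\end{proposition}

\begin{proof}
Put $G_n=\sup_{\mathsf v\in\mathcal V^n}G\circ\mathsf v$. For
$0\le i\le d$, define
\[
 S_i=\sum_{0\le j<K^i}\zeta^jF\circ\sh^j,\qquad
 \mathcal M_i=\sum_{0\le j<K^i}(G_{2i}\circ\sh^j)^2,\qquad
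 I_i=\int\frac{|S_i|^p}{\mathcal M_i^{p/2-1}}\,d\mu .
\]
Clearly $I_0\le\int(G^*)^2\,d\mu$. We claim that, for $1\le i\le d$,
\begin{equation}\label{eq:step}
 I_i\ll K^{1+1/d}I_{i-1}+K^i\int(G^*)^2\,d\mu .
\end{equation}
Since $d\le1/\varepsilon$ and $\mathcal M_d\le\mathcal M$, iteration
then proves \eqref{eq:weighted}.

Write $L=K^i$ and $\mathsf u_c=\mathsf u_{L,c}$, and fix $y\in X$. For
$0\le l<K$, put
\[
 \mathcal N_l=\sum_{lL/K\le j<(l+1)L/K}G_{2i-1}(\sh^jy)^2,\qquad
 \mathcal N=\sum_l\mathcal N_l .
\]
By (i) and the symmetry of $\mathcal V$, for $|c|\le2Q$ we have
\begin{equation}\label{eq:weights}
 \mathcal M_{i-1}(\sh^{lL/K}\mathsf u_cy)\le\mathcal N_l,\qquad
 \mathcal N\le\mathcal M_i(\mathsf u_cy).
\end{equation}

Consider the functions
\[
 f_l(c)=\zeta^{lL/K}\chi(|c|/Q)\,S_{i-1}(\sh^{lL/K}\mathsf u_cy),
\]
whose sum is $\chi(|c|/Q)S_i(\mathsf u_cy)$. For an amplitude $a$ in
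(ii), the Fourier transform of $\chi(|c|/Q)a(c)$ at $\xi$ is
$O_N(Q^k(1+Q|\xi|)^{-N})$. As $QK^{-k}\ge K$, a smooth truncation to
$|\xi|\le K^{-k}$ has a negligible effect in $L^p$. The total number of
amplitudes is at most $x^{10}(L\mathcal N)^{1/2}$. We may therefore
apply \eqref{eq:BDG}, with $\epsilon=1/(pd)$, to obtain
\[
 \int_{|c|\le Q}|S_i(\mathsf u_cy)|^p\,dc
 \ll K^{1/d}\Bigl(\sum_l\|f_l\|_p^2\Bigr)^{p/2}+\mathcal N^{p/2}.
\]
H\"older's inequality gives
\[
 \Bigl(\sum_l\|f_l\|_p^2\Bigr)^{p/2}
 \le\mathcal N^{p/2-1}\sum_l\frac{\|f_l\|_p^p}{\mathcal N_l^{p/2-1}} .
\]
Divide by $\mathcal N^{p/2-1}$ and use \eqref{eq:weights}. This yields
\[
 \int_{|c|\le Q}\frac{|S_i|^p}{\mathcal M_i^{p/2-1}}(\mathsf u_cy)\,dc
 \ll K^{1/d}\sum_l\int_{|c|\le2Q}
 \frac{|S_{i-1}|^p}{\mathcal M_{i-1}^{p/2-1}}(\sh^{lL/K}\mathsf u_cy)\,dc
 +\mathcal N .
\]
Integrate over $y$. Since $\sh$ and $\mathsf u_c$ preserve $\mu$,
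division by $Q^k$ gives \eqref{eq:step}.

Finally, on the set where $\varpi>0$, write
\[
 |S|=\Bigl(\frac{|S|^p}{\mathcal M^{p/2-1}\varpi}\Bigr)^{1/p}
 \cdot\mathcal M^{1/2-1/p}\cdot\varpi^{1/p}\cdot1^{1/2-1/p}.
\]
H\"older's inequality for $\nu$, followed by \eqref{eq:weighted},
proves \eqref{eq:sampling}.
\end{proof}

\end{document}
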